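\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{prf}{{\bf Proof.}}{\hfill$\Box$\\[1mm]}
\def\bQ{\mathbb{Q}}\def\bR{\mathbb{R}}\def\bZ{\mathbb{Z}}\def\bC{\mathbb{C}}
\def\bS{\mathbb{S}}\def\bA{\mathbb{A}}\def\bB{\mathbb{B}}\def\bM{\mathbb{M}}
\def\bP{\mathbb{P}}\def\bY{\mathbb{Y}}
\def\Heis{\mathrm{Heis}}\def\Sym{\mathrm{Sym}}

\begin{document}
\title{Hopf cyclic Pontryagin classes and the existence of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\centerline{MSC: 57R32, 57R30, 58B34, 55P42}

\begin{abstract}
We prove that every field of $k$-planes on a manifold of dimension $n+k$ is homotopic to the tangent field of a $C^\infty$ foliation, provided $5k<3n$. Thurston proved this for $k\leq 2$, and the Haefliger-Thurston conjecture predicts it for $k\leq n+1$. We also show that the Pontryagin classes in the Hopf cyclic cohomology of the codimension $n$ Connes-Moscovici Hopf algebra are linearly independent on foliations up to degree $8n/5$. The Pontryagin character is nonzero in every degree $4j<2n$, which apart from the single degree $2n$ is all that Bott's vanishing theorem allows. The foliations are assembled from actions of rational Heisenberg groups.
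\end{abstract}

\section{The Connes-Moscovici Hopf algebras and Haefliger's space $B\Gamma_n$}

Connes and Moscovici \cite{cm} attached to foliations of codimension $n$ a Hopf algebra $\mathcal H_n$, whose cyclic cohomology contains the cocycles of their transverse index formula. Hadfield and Majid \cite{hm} constructed $\mathcal H_1$ as a bicrossproduct, starting from a factorisation of the diffeomorphism group of the line. Moscovici and Rangipour treated every $n$ and used the bicrossproduct structure to compute cohomology \cite{mr1,mr2}. Relative to $O(n)$, the periodic cyclic cohomology of $\mathcal H_n$ is the Gelfand-Fuks cohomology $H^*(WO_n)$. This contains the algebra of Pontryagin classes, truncated above degree $2n$.

These classes are universal, and the algebra does not tell us whether they are nonzero on any actual foliation. That is the cohomological part of an older problem: which vector bundles are normal bundles of foliations? Both questions concern the following space \cite{hae}.

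\begin{defn}
Let $\Gamma_n$ be the \'etale groupoid of germs of $C^\infty$ diffeomorphisms of $\bR^n$. The derivative defines a map $B\Gamma_n\to BO(n)$, whose homotopy fibre we denote by $F_n$. A Haefliger structure on a space $X$ is a map $X\to B\Gamma_n$, and its normal bundle is classified by the composite to $BO(n)$.
\end{defn}

Bott \cite{bott} showed that rational Pontryagin polynomials of degree greater than $2n$ vanish on $B\Gamma_n$. Hence a plane field whose dimension is large compared with its codimension need not be homotopic to a foliation. The Haefliger-Thurston conjecture says that $F_n$ is $2n$-connected; see \cite{hur,nar}. It would imply that every plane field of codimension $n$ and dimension $k\leq n+1$ is homotopic to a foliation, and that Bott's bound is sharp.

Mather and Thurston \cite{mat,th1} proved that $F_n$ is $(n+1)$-connected. This gives the statement about plane fields for $k\leq2$ \cite{th2}, and the independence of Pontryagin monomials up to degree $n+2$. Products of such examples detect some classes of higher degree, for instance powers of $p_1$ (compare \cite{km}). In finite differentiability Tsuboi obtained larger connectivity ranges \cite{ts1,ts2}, but these give nothing for $C^\infty$. We know of no earlier result for $C^\infty$ foliations which applies to all plane fields of a given dimension $k>2$ and large codimension.

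Our main result (Theorem \ref{main}) is the following.
\begin{center}
\emph{If $5k<3n$, every smooth plane field of dimension $k$ and codimension $n$\\ is homotopic to a $C^\infty$ foliation.}
\end{center}
There is no hypothesis on the manifold, on orientability, or on characteristic classes. We do not improve the connectivity of $F_n$. Instead we construct a section of $B\Gamma_n\to BO(n)$ over the $(n+k)$-skeleton.

In the first part of the paper we construct the Haefliger structures that we need. The rational Heisenberg group acts on $\bR^m\times\bC$, rotating $\bC$ through an angle which depends on the point of $\bR^m$. The resulting plane bundle has Euler class $x$ with $x^m\neq0$. Gluing in a second action gives $x^{m+1}\neq0$, still in codimension $m+2$. We multiply these structures together to obtain a commutative algebra $\bY$ whose rational homology agrees with that of $BO(n)$ up to degree $8n/5$. This already proves the statements about Pontryagin classes (Theorem \ref{pont}). A separate action, involving $SL_2(\bQ)$, detects the multiples of the Euler class when $n$ is even.

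In the second part we pass from rational homology to an actual section. In our range of dimensions the obstruction is stable. Its completion at a prime vanishes, by transfer from the torsion subgroup of the normaliser of a maximal torus. What remains is a rational class, and the structures of the first part show that it is zero.

Several ingredients come from elsewhere. That a Heisenberg group modulo a central $\bZ$ has flat bundles with a nonzero rational characteristic class goes back to Goldman \cite{gol}. The use of roots of unity together with the Becker-Gottlieb transfer \cite{bg} is familiar from Milnor \cite{mil}. We borrow the method of building algebras from cells, graded by rank, from Galatius, Kupers and Randal-Williams \cite{gkr}.

\section{Preliminaries}

In this section we recall two theorems on foliations and restate the lifting problem in terms of spectra. We then describe the product structure and the homology theories with which we compute. All colimits and tensor products are derived. We use commutative ($E_\infty$) algebras and their modules as in \cite{lur}, and completions of spectra as in \cite{bou}.

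\subsection{The theorems of Mather and Thurston}

\begin{thm}\label{conn}\cite{mat,th1}
The space $F_n$ is $(n+1)$-connected.
\end{thm}

\begin{thm}\label{hprin}\cite{th2}
Let $\xi$ be a smooth plane field of codimension $n\geq2$ on a manifold $M$ without boundary. If the classifying map of $TM/\xi$ lifts to $B\Gamma_n$, then $\xi$ is homotopic through plane fields to the tangent field of a $C^\infty$ foliation.
\end{thm}

A smooth action of a discrete group $G$ on $\bR^n$ gives a functor from its transformation groupoid to $\Gamma_n$, and so a Haefliger structure on $BG$. Let $\mu\cong\bQ/\bZ$ be the group of roots of unity in $SO(2)$. Let $O_\mu\subset O(2)$ be the discrete group generated by $\mu$ and complex conjugation. The map $BO_\mu\to BO(2)$ has fibre $K(\bQ,1)$, so it is a mod $\ell$ homology equivalence for every prime $\ell$.

\subsection{The stable obstruction}

An $O(n)$-spectrum is a functor from $BO(n)$ to spectra. For a space $X$ over $BO(n)$, let $[X]$ be the suspension spectrum of the homotopy fibre with a disjoint base point added. Thus $[BO(n)]$ is the sphere spectrum $\bS$ with trivial action, and the homotopy orbit spectrum $[X]_{hO(n)}$ is $\Sigma^\infty_+X$. By the homology or cohomology of an $O(n)$-spectrum $Y$ we mean that of $Y_{hO(n)}$.

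For $O(n)$-spectra $D,Y$, let $D^i(Y)$ be the group of homotopy classes of maps $Y\to\Sigma^iD$, and put $D^i(X)=D^i([X])$. Suppose that $D$ has finitely many nonzero homotopy groups. Its Postnikov tower then gives $D^i(Y)$ a finite filtration by subquotients of
\begin{equation}\label{ahss}
H^{i+j}(Y;\pi_jD),
\end{equation}
where $\pi_jD$ is a local system through $\pi_0O(n)=\bZ/2$.

Put $\bM_n=[B\Gamma_n]$, and define $E_n$ and $o$ by the cofibre sequence
$$E_n\longrightarrow \bM_n\longrightarrow\bS\stackrel{o}{\longrightarrow}\Sigma E_n .$$
By Theorem \ref{conn}, $\pi_jE_n=0$ for $j\leq n+1$. Hence a map $Y\to\bM_n$ extends over a cell $O(n)_+\wedge D^i$ of dimension $i\leq n+2$, compatibly with any given extension of $Y\to\bS$.

\begin{lemma}\label{stable}
Let $d\leq2n$, and suppose that $o$ is zero in $(\tau_{<d}E_n)^1(BO(n))$, where $\tau_{<d}$ is Postnikov truncation. Then every map to $BO(n)$ from a CW complex $X$ of dimension at most $d$ lifts to $B\Gamma_n$.
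\end{lemma}
\begin{prf}
For dimension reasons $E_n^1(X)\to(\tau_{<d}E_n)^1(X)$ is injective, so $o$ is null on $X$. For a space $F$, let $Q_1F$ be the homotopy fibre over $1$ of $\Omega^\infty\Sigma^\infty_+F\to\Omega^\infty\bS$. A null-homotopy of $o$ is a section over $X$ of the associated bundle with fibre $Q_1F_n$. After a choice of base point, the natural map $F_n\to Q_1F_n$ becomes $F_n\to\Omega^\infty\Sigma^\infty F_n$. This is $(2n+3)$-connected by the Freudenthal theorem, so the section lifts to the bundle with fibre $F_n$.
\end{prf}

\begin{lemma}\label{split}
Let $D$ be a rational $O(n)$-spectrum whose homotopy groups lie in degrees $n+1,\ldots,d-1$, where $d\leq 2n$. Then $D\simeq D^+\oplus D^-$, where a reflection acts on $\pi_*D^\pm$ by $\pm1$.
\end{lemma}
\begin{prf}
The cohomology of $BO(n)$ with coefficients in the rational sign representation is zero if $n$ is odd. If $n$ is even it consists of the multiples of the Euler class by Pontryagin polynomials. In both cases it vanishes below degree $n$. Each $\pi_jD$ is the sum of its two eigenspaces. The components of the $k$-invariants between eigenspaces of opposite sign lie in groups built from the above cohomology in degrees less than $n$, so they vanish. The result follows by induction up the Postnikov tower.
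\end{prf}

\subsection{Products and homology}\label{products}

Consider sequences $Y=(Y_n)_{n\geq0}$, where $Y_n$ is an $O(n)$-spectrum. We call $n$ the rank. These form a symmetric monoidal category with
$$(Y\otimes Y')_n=\bigoplus_{a+b=n}O(n)_+\wedge_{O(a)\times O(b)}(Y_a\wedge Y'_b).$$
The product of germs makes $\coprod_n\Gamma_n$ a topological permutative category, and the derivative respects this structure. So $\bM=(\bM_n)$ and $\bB=([BO(n)])$ are commutative algebras, and $\bM\to\bB$ is a map of algebras. Let $W_m$ be the group of signed permutation matrices acting on $\bR^m$. We obtain a third commutative algebra $\bA=([BW_m])$, with a map $\bA\to\bM$.

Fix a prime $\ell$, and let $C(Y)$ be the integral chain complex of $\bigoplus_n(Y_n)_{hO(n)}$, graded by rank. We use two homology theories, with values in vector spaces over $K=\bQ$ and $K=\bQ_\ell$:
$$H^{\bQ}(Y)=H_*\big(C(Y)\otimes\bQ\big),\qquad H^{\bQ_\ell}(Y)=H_*\big(C(Y)^\wedge_\ell\otimes\bQ\big).$$
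The completion is derived and is taken in each rank. The second theory is invariant under mod $\ell$ equivalences. For example $BO_\mu$ is rationally a point, but has the same $H^{\bQ_\ell}$ as $BO(2)$.

We apply $H^{\bQ_\ell}$ only to connective objects whose mod $\ell$ homology is finite-dimensional in each rank and degree. Their completed complexes are equivalent to complexes of finitely generated free $\bZ_\ell$-modules. On such objects both chain functors commute with tensor products and finite colimits. They also commute with homotopy orbits of finite groups and with geometric realisations, since each degree is determined by a finite skeleton. Hence they commute with relative tensor products and symmetric powers.

Let $\sigma$ be the class of a point in rank one. Let $b_j\in H_{4j}(BO(2))$ be dual to $p_1^j$. The classical computation of the cohomology of $BO(n)$ says that
\begin{equation}\label{HB}
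H^K(\bA)=K[\sigma],\qquad H^K(\bB)=K[\sigma,b_1,b_2,\ldots],\qquad b_0=\sigma^2 .
\end{equation}

\section{Heisenberg groups and the Pontryagin classes}

We construct an $\bA$-module over $\bM$ in which the class $b_j$ appears in rank $2j+1$, and $b_1$ appears in rank $2$. The algebra $\bY$ is generated by this module. We compute both of its homologies, and deduce the independence of the Pontryagin classes.

\subsection{The module $\bP$}

\begin{defn}
Let $V=\bQ^m$, and let $\Heis_m$ be the group of maps of $\bR^m\times\bR$ of the form
$$(y,\theta)\mapsto(y+v,\ \theta+\varphi(y)+c),\qquad v\in V,\ \varphi\in V^*,\ c\in\bQ .$$
Let $W_m$ act on $y$, and put $\iota(y,\theta)=(y,-\theta)$ and $\psi(y,\theta)=(y,2\theta)$. Define
$$G_m=\Heis_m\rtimes(W_m\times\langle\iota\rangle),\qquad G'_m=G_m\rtimes\langle\psi\rangle,\qquad \bar G_m=G_m/\bZ,$$
where $\bZ$ is the group of integer translations of $\theta$.
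\end{defn}

We let $G_m$ and $G'_m$ act on $\bR^{m+2}$, fixing an extra coordinate $\rho$. The group $\bar G_m$ acts on $\bR^m\times\bC$ by
$$(y,z)\mapsto(y+v,\ e^{2\pi i(\varphi(y)+c)}z),$$
with $\iota$ acting by complex conjugation. Note that $\bar G_0=O_\mu$. The local diffeomorphism
\begin{equation}\label{exp}
(y,\theta,\rho)\mapsto(y,e^{\rho+2\pi i\theta})
\end{equation}
intertwines the actions of $G_m$ and $\bar G_m$. Its germs form a natural transformation between the corresponding functors to $\Gamma_{m+2}$. Therefore the homotopy pushout
$$Q_m=B\bar G_m\cup_{BG_m}BG'_m$$
carries a Haefliger structure of codimension $m+2$, which is in fact real analytic.

Placing the coordinates of $\bR^l$ in front gives homomorphisms $W_l\times G_m\to G_{l+m}$, and similarly for $G'_m$ and $\bar G_m$. They are strictly associative, and are compatible with the actions and with (\ref{exp}). So $\coprod Q_m$ is a module over $\coprod BW_l$, and its map to $\coprod B\Gamma_n$ is a map of modules.

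The map $\psi$ of $\bR^2$ preserves orientation, so by Theorem \ref{conn} the corresponding loop in $B\Gamma_2$ bounds a disc. Attach this disc freely as a module cell:
$$P_m=Q_m\cup_{BW_m\times S^1}(BW_m\times D^2).$$
We obtain an $\bA$-module $\bP$ with $\bP_{m+2}=[P_m]$, and a module map $\bP\to\bM$.

The derivatives of all the maps above are block triangular, with diagonal blocks in $W_m$ and $GL_2(\bR)$. Hence the normal bundle of $P_m$ is the sum of a bundle with finite structure group and a plane bundle $L$. A tilde will denote the orientation cover of $L$, or the subgroup of index two obtained by omitting $\iota$. Let $x$ be the Euler class of $L$ on this cover.

\begin{lemma}\label{Q}
We have $H^*(\tilde Q_m;\bQ)=\bQ[x]/(x^{m+2})\oplus\bQ\lambda$, where $\lambda$ has degree one and is dual to the loop $\psi$. The involution $\iota$ fixes $\lambda$ and sends $x$ to $-x$.
\end{lemma}
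\begin{prf}
The group $\tilde{\bar G}_m$ is an extension of $(V\oplus V^*)\rtimes W_m$ by the torsion group $\mu$. Its rational cohomology is therefore $\Lambda^*(V^*\oplus V)^{W_m}$. Invariance under sign changes leaves the polynomials in the forms $dy_i\wedge d\varphi_i$. Invariance under permutations then leaves the powers of $\omega=\sum dy_i\wedge d\varphi_i$. By (\ref{exp}), $B\tilde G_m$ is the circle bundle of $L$ over $B\tilde{\bar G}_m$. So $x$ is the class of the central extension of $\tilde{\bar G}_m$ by $\bZ$, which is $\pm\omega$ by the commutator formula in $\Heis_m$. Thus
$$H^*(\tilde{\bar G}_m;\bQ)=\bQ[x]/(x^{m+1}).$$

By the Gysin sequence, $H^*(\tilde G_m;\bQ)$ is spanned by $1$ and a class of degree $2m+1$. The latter is the top class of $\Heis_m$. Conjugation by $\psi$ doubles $\varphi$ and $c$, so it acts on this class by $2^{m+1}$. By the Wang sequence, $H^*(\tilde G'_m;\bQ)$ is spanned by $1$ and $\lambda$. Both classes extend over $\tilde Q_m$, because $\lambda$ vanishes on $\tilde G_m$. Hence
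$$0\to H^*(\tilde Q_m,B\tilde G'_m)\to H^*(\tilde Q_m)\to H^*(B\tilde G'_m)\to0$$
is exact. By excision the first term is the cohomology of the disc bundle of $L$ relative to its circle bundle. It has basis $Ux^i$ for $0\leq i\leq m$, where $U$ is the Thom class. The field $\partial/\partial\rho$ is a nowhere zero section of $L$ over $B\tilde G'_m$, and it is the radial section on the circle bundle. So $U$ maps to $x$, and the result follows.
\end{prf}

\begin{prop}\label{HP}
For both choices of $K$, the map $H^K(\bP)\to H^K(\bB)$ is injective. Its image is the free $K[\sigma]$-module on the following classes.
\begin{enumerate}
\item For $K=\bQ$, the classes $b_0$ and $\sigma^{2j-1}b_j$ with $j\geq1$.
\item For $K=\bQ_\ell$, the classes $b_j$ with $j\geq0$. These come from $BO_\mu\subset P_0$.
\end{enumerate}
\end{prop}
\begin{prf}
The attached cell kills $\lambda$. By Lemma \ref{Q}, $H^*(P_m;\bQ)$ has basis $x^{2j}$ with $2j\leq m+1$. The total rational Pontryagin class of the normal bundle is $1+x^2$. So the dual basis maps to the classes $\sigma^mb_j$ with $2j\leq m+1$. This proves 1.

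A finite-dimensional $\bQ$-vector space has the mod $\ell$ homology of a point, and hence so does $\Heis_m$. The inclusions
$$W_m\times O_\mu\subset\bar G_m,\qquad W_m\times\langle\iota\rangle\subset G_m,\qquad W_m\times\langle\iota\rangle\times\langle\psi\rangle\subset G'_m$$
are therefore mod $\ell$ equivalences. Thus $H^{\bQ_\ell}$ of $BG_m$ is that of a point, and so is that of $BG'_m$ with the cell attached. It follows that $BW_m\times BO_\mu\to P_m$ is an isomorphism on $H^{\bQ_\ell}$. This proves 2.
\end{prf}

\subsection{Two further cells}

The class $b_1$ appears in $H^\bQ(\bP)$ only from rank three onwards. Theorem \ref{conn} allows us to move it to rank two.

\begin{prop}\label{cells}
There is an $\bA$-module $\bP'$, with module maps $\bP\to\bP'\to\bM$ whose composite is the given map, such that:
\begin{enumerate}
\item $H^\bQ(\bP')$ maps isomorphically onto the free $\bQ[\sigma]$-module on $b_0$, $b_1$ and $\sigma^{2j-1}b_j$ with $j\geq2$;
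\item $H^{\bQ_\ell}(\bP')=H^{\bQ_\ell}(\bP)\oplus\bQ_\ell\,u$, where $u$ has rank $2$ and degree $4$, and $\sigma u=0$.
\end{enumerate}
\end{prop}
\begin{prf}
Let $J$ be the cofibre of $\bP_2\to\bS$. By Lemma \ref{Q}, $x\neq0$ on $\tilde P_0$ and $H_1(\tilde P_0;\bQ)=0$. Hence $H_2(J_{hSO(2)};\bQ)=0$. By the Gysin sequence the map
$$\pi_4J\otimes\bQ\to H_4(J_{hO(2)};\bQ)=\bQ b_1$$
is onto. Choose an element of $\pi_4J$ with nonzero image. It specifies a $4$-cell attached to $\bP_2$, and an extension of the map to $\bS$ over this cell. The extension lifts to $\bM_2$ because $\pi_3E_2=0$. Attach the cell freely as a module cell, and call the result $\bP^+$. Since $H_3^K(\bP_2)=0$, we have
$$H^K(\bP^+)=H^K(\bP)\oplus K[\sigma]u,$$
where $u$ is the class of the new cell, corrected by a multiple of $b_1$ when $K=\bQ_\ell$ so that it maps to zero in $\bB$. When $K=\bQ$ we scale $u$ so that it maps to $b_1$.

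Let $J'$ be the fibre of $\bP_3^+\to\bS$. Its lowest nonzero rational homology group is in degree $4$, and is spanned by $\sigma u-\sigma b_1$. Now $O(3)=SO(3)\times\{\pm1\}$. Orbits for $\{\pm1\}$ rationally select a direct summand, and orbits for the connected group $SO(3)$ do not change the lowest homology group. So a nonzero multiple of this class comes from $\pi_4J'$. Use it to attach a free module cell of dimension $5$ in rank $3$, with its extension to $\bS$. This lifts to $\bM_3$ because $\pi_4E_3=0$. Call the result $\bP'$.

Rationally we have divided by the free submodule generated by $\sigma u-\sigma b_1$, which gives 1. In $H^{\bQ_\ell}$ the attaching class maps to zero in $\bB$. Its coefficient on $\sigma$ times the $4$-cell is an integer, the same as in the rational calculation, and so is nonzero. The attaching class is therefore a nonzero multiple of $\sigma u$, which gives 2.
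\end{prf}

\subsection{The algebra $\bY$}

Let $I=[\mathrm{point}]$, placed in rank two. Base points of $P_0$ and $BW_2$ give maps $I\to\bP'$ and $I\to\bA$. They become homotopic in $\bM$, since $B\Gamma_2$ is connected. Write $\Sym_\bA$ for the free commutative $\bA$-algebra on a module.

\begin{defn}
We define $\bY$ to be the pushout of commutative algebras
$$\bY=\Sym_\bA(\bP')\otimes_{\Sym_\bA(\bA\otimes I)}\bA ,$$
with its induced map to $\bM$.
\end{defn}

\begin{thm}\label{HY}
The map $H^\bQ(\bY)\to H^\bQ(\bB)$ is injective, and
$$H^\bQ(\bY)=\bQ[\sigma,b_1,\sigma^3b_2,\sigma^5b_3,\ldots],\qquad H^{\bQ_\ell}(\bY)=\bQ_\ell[\sigma,u,b_1,b_2,\ldots]/(\sigma u).$$
In rank $n$, the image of $H^\bQ(\bY)$ contains every class of degree $4q$ with $\lfloor5q/2\rfloor\leq n$.
\end{thm}
\begin{prf}
By Section \ref{products} we may calculate with differential graded algebras over $K[\sigma]$. This ring has global dimension one, so a module is determined by its homology. The chains of $\Sym_\bA(\bP')$ are thus the free graded commutative algebra on a free resolution of $H^K(\bP')$. The pushout sets the polynomial generator $b_0$ equal to $\sigma^2$.

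For $K=\bQ$ the module is free, and its remaining generators are algebraically independent over $\bQ[\sigma]$ in (\ref{HB}). For $K=\bQ_\ell$ the resolution has one further generator $w$, of degree $5$, with $dw=\sigma u$. Since $\sigma u$ is not a zero divisor, we obtain the stated quotient.

The generator involving $b_j$ has rank $2$ if $j=1$, and rank $2j+1$ otherwise. In both cases its rank is at most $5j/2$. A monomial of degree $4q$ in the $b_j$ therefore appears in a rank at most $\lfloor 5q/2\rfloor$. Multiplication by $\sigma$ gives it in all higher ranks.
\end{prf}

For the lifting problem we use the following consequence. Write $n=2r+a$ with $a\in\{1,2\}$, and define
$$Y=\bA_1\otimes\bY_{n-1},\qquad Y'=\big[B\big(O(1)^a\times(O_\mu\wr\Sigma_r)\big)\big].$$
These are $O(n)$-spectra with maps to $\bM_n$, the second coming from the linear action. Multiplication in $\bY$ and the inclusion $BO_\mu\subset P_0$ give a map $Y'\to Y$ over $\bM_n$.

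\begin{cor}\label{test}
\begin{enumerate}
\item The cofibre of $Y\to\bS$ has zero rational homology in degrees less than $8n/5$.
\item If $J$ is the cofibre of $Y'\to Y$, then the $\ell$-completed chain complex of $J_{hSO(n)}$ has finite homology groups in degrees less than $2n-2$.
\end{enumerate}
\end{cor}
\begin{prf}
If $4q<8n/5$ then $\lfloor5q/2\rfloor\leq n-1$. So 1 follows from Theorem \ref{HY}.

The map $Y'\to Y$ is obtained by tensoring a map $Y''\to\bY_{n-1}$ with $\bA_1$. If $J''$ is the cofibre of the latter, then $J_{hSO(n)}\simeq J''_{hO(n-1)}$. The homology $H^{\bQ_\ell}(Y'')$ is $\sigma^{a-1}$ times the $r$th symmetric power of the span of $b_0,b_1,\ldots$. It maps isomorphically onto the span of the monomials of rank $n-1$ which do not involve $u$. A nonzero monomial involving $u$ does not involve $\sigma$. It is a product of generators of rank $2$ and degree at least $4$, and so has degree at least $2n-2$. Below this degree the completed homology of $J''$ is finitely generated over $\bZ_\ell$ and rationally zero.
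\end{prf}

\subsection{Relation to Hopf cyclic cohomology}

\begin{thm}\label{pont}
\begin{enumerate}
\item The map $H^i(BO(n);\bQ)\to H^i(B\Gamma_n;\bQ)$ is injective for $i\leq8n/5$.
\item If $2j<n$, the component $\mathrm{ph}_j$ of degree $4j$ of the Pontryagin character is nonzero on $B\Gamma_n$. It is detected by a real analytic Haefliger structure.
\end{enumerate}
\end{thm}
\begin{prf}
By Theorem \ref{HY}, the composite $\bY_n\to\bM_n\to\bS$ is onto in rational homology in degrees at most $8n/5$. This gives 1. On $Q_{n-2}$ we have $\mathrm{ph}_j=2x^{2j}/(2j)!$, which is nonzero for $2j\leq n-1$ by Lemma \ref{Q}. This gives 2.
\end{prf}

The Hopf cyclic Pontryagin classes of $\mathcal H_n$ correspond to the Pontryagin classes in $H^*(WO_n)$ \cite{cm,mr2}. The characteristic homomorphism of Bott and Haefliger \cite{bh} sends these to the real Pontryagin classes of the normal bundle. So Theorem \ref{pont} says that no linear relation among them holds on all foliations, up to degree $8n/5$. (A Haefliger structure on a finite complex is induced from a foliation of an open manifold \cite{hae}.) By Bott's theorem $\mathrm{ph}_j$ vanishes when $2j>n$, so for the Pontryagin character only the case $n=2j\geq4$ is left undecided.

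\section{Flat bundles and the Euler class}\label{euler}

When $n$ is even we must also detect the multiples of the Euler class. For this we let a group with a flat bundle of nonzero Euler number act on the space $V$. Throughout this section $n$ is even, $d=n+k$, and $5k<3n$.

\subsection{The space $Z$}

The following fact is well known.

\begin{lemma}\label{surface}
There is a closed oriented surface $S$ with a homomorphism $\pi_1S\to SL_2(\bQ)$ whose flat plane bundle has nonzero Euler number.
\end{lemma}
\begin{prf}
Second homology classes are represented by surfaces, so it suffices to show that the Euler class is nonzero in $H^2(SL_2(\bQ);\bQ)$. Otherwise the preimage of $SL_2(\bQ)$ in the universal cover of $SL_2(\bR)$ has a homomorphism $f$ to $\bQ$ which is injective on $\pi_1SL_2(\bR)$. Let $u_\pm(s)$ be the lifted upper and lower unipotent one-parameter subgroups. Since $u_\pm(1)$ is conjugate to $u_\pm(4)$, $f$ vanishes on it. But $(u_+(1)u_-(-1)u_+(1))^4$ lies in $\pi_1SL_2(\bR)$, and is nontrivial because the universal cover is torsion free. This is a contradiction.
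\end{prf}

Put $t=\lfloor k/4\rfloor$ and $m=n-2t$. Then $m$ is even and $m\geq3t$. Let $B=S^{\times m/2}$ be the product of $m/2$ copies of the surface, so that $\Lambda=\pi_1B$ acts on $V=\bQ^m$. Consider the group of maps of $\bR^m\times\bC^t$ of the form
$$(y,z_1,\ldots,z_t)\mapsto\big(y+v,\ e^{2\pi i(\varphi_1(y)+c_1)}z_1,\ldots,e^{2\pi i(\varphi_t(y)+c_t)}z_t\big),$$
with $v\in V$, $\varphi_i\in V^*$ and $c_i\in\bQ/\bZ$. Let $G$ be its semidirect product with $\Lambda$. Then
$$G/\mu^t=\mathcal V\rtimes\Lambda,\qquad \mathcal V=V\oplus(V^*)^t .$$
We define $Z=BG$, with its Haefliger structure of codimension $n$. Its normal bundle is oriented, and is the sum of the flat bundle from $B$ and $t$ complex line bundles $L_i$.

\subsection{Detection of the Euler part}

\begin{prop}\label{detect}
Let $D$ be a rational $O(n)$-spectrum with homotopy groups in degrees $n+1,\ldots,d-1$, on which a reflection acts by $-1$. Then $D^1(BO(n))\to D^1(Z)$ is injective.
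\end{prop}
\begin{prf}
We extend scalars to $\bR$ and first describe $D$-cohomology by differential graded modules. Put $\pi=\pi_*D$ and
$$R=H^*(BSO(n))=R^+\oplus eR^+,\qquad R^+=\bR[p_1,\ldots,p_{n/2}],\quad p_{n/2}=e^2 .$$
The free algebra $R$ is a model for the cochains of $BSO(n)$. The sections of $D$ over $BSO(n)$ form an $R$-module. By the Postnikov tower this has a model $(\pi\otimes R,\partial)$, where $\pi_j\otimes R^i$ has degree $i-j$. Let $X$ be a space over $BSO(n)$ whose rational homology is of finite type, and let $R\to A$ be a model of its structure map. Then
$$D^*(X)=H(\pi\otimes A,\partial).$$
Indeed the natural comparison map is an isomorphism for Eilenberg-MacLane spectra, and hence in general by induction.

The coefficients of $\partial$ have degree less than $k$, so they lie in $R^+$. Therefore
$$D^1(BSO(n))=H^1(\pi\otimes R^+)\oplus H^1(\pi\otimes eR^+),$$
and the first summand maps isomorphically to $D^1(BSO(n-1))$. Restriction from $BO(n)$ to its double cover is injective. Also $D^*(BO(n-1))=0$, because $n-1$ is odd. So $D^1(BO(n))$ embeds in the second summand.

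Next we describe a model for $Z$. The group $G$ acts on the contractible manifold $\tilde B\times\mathcal V_\bR$, where $\tilde B$ is the universal cover. Its invariant forms are
$$A=\Omega^*(B;\Lambda^*\mathcal V_\bR^*).$$
They form a model for $Z$ by the Hochschild-Serre spectral sequence, since $\mu^t$ is torsion and $H^*(\mathcal V;\bR)=\Lambda^*\mathcal V_\bR^*$. Write $(y,\eta_1,\ldots,\eta_t)$ for the coordinates on $\mathcal V_\bR$, and $2\pi\theta_i$ for the argument of $z_i$. The bundle $L_i$ has the invariant connection form $d\theta_i-\langle\eta_i,dy\rangle$. Up to sign, its Euler class is thus represented by $\omega_i=\langle d\eta_i,dy\rangle$.

A flat bundle has zero real Pontryagin classes. Since $R$ is free, we may therefore model $Z\to BSO(n)$ by
$$p_j\mapsto e_j(\omega_1^2,\ldots,\omega_t^2),\qquad e\mapsto\epsilon\,\omega_1\cdots\omega_t .$$
Here $e_j$ is the elementary symmetric polynomial, and $\epsilon$ is a top form on $B$ with $\int_B\epsilon\neq0$, by Lemma \ref{surface}.

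We claim that the $GL_m$-invariants in $\Lambda^*\mathcal V_\bR^*$ are
\begin{equation}\label{inv}
\bR[\omega_1,\ldots,\omega_t]/(\mbox{monomials of length}>m).
\end{equation}
Invariance under scalars confines them to the spaces $\Lambda^jV^*_\bR\otimes\Lambda^j(V_\bR\otimes\bR^t)$. By the Cauchy formula the invariants there form the irreducible $GL_t$-module $S^j(\bR^t)$ if $j\leq m$, and are zero otherwise. The monomials of length $j\leq m$ span a submodule containing $\omega_1^j\neq0$. This proves the claim.

Define a map $\beta$ on $A$ in three steps. First project the coefficients onto the $GL_m$-invariants. Then integrate over $B$, to obtain an element of (\ref{inv}). Finally project onto the part $T$ which is symmetric in the $\omega_i$ and odd in each of them. Each step is an $R^+$-linear chain map, where $T$ has zero differential and degrees are shifted by $m$. For $f\in R^+$ we have
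$$\beta(ef)=\Big(\int_B\epsilon\Big)\,\omega_1\cdots\omega_t\,f(\omega_1^2,\ldots,\omega_t^2).$$
So $eR^+\to T$ is onto. It is injective on those $ef$ with $\deg f\leq4t$, because $3t\leq m$ and there are $t$ variables. Its kernel $N$ is therefore concentrated in degrees at least $n+4t+4>d$. Hence $\pi\otimes N$ is zero in degree one, and $H^1(\pi\otimes eR^+)\to H^1(\pi\otimes T)$ is injective. This map factors through $H^1(\pi\otimes A)=D^1(Z)$.
\end{prf}

\subsection{Comparison with roots of unity}

\begin{lemma}\label{zigzag}
There is a diagram of oriented spaces over $B\Gamma_n$,
$$Z\longleftarrow B\times B\mu^t\longrightarrow X^{m/2}\times B\mu^t\longleftarrow B\mu^{n/2},$$
in which $\mu^{n/2}$ acts linearly on $\bC^{n/2}$ and the two arrows pointing left are mod $\ell$ equivalences.
\end{lemma}
\begin{prf}
The first arrow is induced by $\Lambda\times\mu^t\subset G$. It is a mod $\ell$ equivalence because $\mathcal V$ is mod $\ell$ acyclic.

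Let $X$ be the homotopy fibre of $p_1:BSO(2)\to K(\bQ,4)$. The map $B\mu\to BSO(2)$ lifts to $X$. The lift is a homology equivalence modulo every prime, and $X$ has the rational homology of $S^2$. So $H_*(X,B\mu;\bZ)$ is $\bQ$ in degree two and zero otherwise. It follows that $H^j(X,B\mu;-)=0$ for $j\geq4$, with any constant coefficients. Since $F_2$ is $3$-connected and $BSO(2)$ is simply connected, the linear Haefliger structure on $B\mu$ extends to $X$.

The classifying map $S\to BSO(2)$ of the flat bundle also lifts to $X$. The structure pulled back from $X$ is homotopic to the flat one, again because $F_2$ is $3$-connected. Taking products gives the other two arrows.
\end{prf}

\section{Existence of foliations}

We now prove that the obstruction of Lemma \ref{stable} vanishes. Let $d=n+k$ with $5k<3n$. By Theorem \ref{conn} we may assume $k\geq3$. Then $n\geq6$, and so $d<8n/5<2n-2$.

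\subsection{Completion at a prime}

Fix a prime $\ell$. Let $D$ be the $\ell$-localisation of $\tau_{<d}E_n$, let $\hat D$ be its $\ell$-completion, and form the fibre sequence
\begin{equation}\label{fracture}
D^\flat\longrightarrow D\longrightarrow\hat D .
\end{equation}
The homotopy groups of $\hat D$ are derived $\ell$-complete and lie in degrees $n+2,\ldots,d$. The spectrum $D^\flat$ is the function spectrum from the Moore spectrum of $\bZ[1/\ell]$ to $D$. It is therefore rational, with homotopy groups in degrees $n+1,\ldots,d-1$.

\begin{lemma}\label{isog}
Let $J$ be a connective $O(n)$-spectrum. Suppose that the homology groups of the $\ell$-completed chain complex of $J_{hSO(n)}$ are finite in degrees at most $d$. Then $\hat D^0(J)$ is a torsion group.
\end{lemma}
\begin{prf}
By (\ref{ahss}) it suffices to consider $H^j(J;\pi)$, where $j\leq d$ and $\pi$ is a derived $\ell$-complete $\bZ[\bZ/2]$-module. This is $\mathrm{Ext}^j_{\bZ[\bZ/2]}(C,\pi)$, where $C$ is the chain complex of $J_{hSO(n)}$. It is unchanged if $C$ is replaced by its completion. It then has a finite filtration by subquotients of the groups $\mathrm{Ext}^{j-i}(H_i(C^\wedge_\ell),\pi)$ with $i\leq d$, and these have finite exponent.
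\end{prf}

Let $N$ be the normaliser of a maximal torus in $O(n)$. Thus $N=O(2)\wr\Sigma_{\lfloor n/2\rfloor}$, with an extra factor $O(1)$ if $n$ is odd. Let $N_\mu$ be the discrete subgroup obtained by replacing $O(2)$ with $O_\mu$. Its linear action lifts $BN_\mu\to BO(n)$ to $B\Gamma_n$.

\begin{lemma}\label{transfer}
The restriction $\hat D^*(BO(n))\to\hat D^*(BN_\mu)$ is split injective, and in degree zero its cokernel is torsion.
\end{lemma}
\begin{prf}
The fibre of $BN_\mu\to BN$ is a $K(\bQ^{\lfloor n/2\rfloor},1)$, so $[BN_\mu]\to[BN]$ is a mod $\ell$ equivalence. It induces an isomorphism on $\hat D^*$. The closed manifold $O(n)/N$ has the rational homology of a point. The transfer \cite{bg} is a map of $O(n)$-spectra $\bS\to[BN]$, whose composite with $[BN]\to\bS$ has degree $\chi(O(n)/N)=1$. So $[BN]\simeq\bS\oplus J$, where the underlying spectrum of $J$ has finite homology groups. The same is then true of $J_{hSO(n)}$, and Lemma \ref{isog} applies.
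\end{prf}

\subsection{Vanishing of the obstruction}

\begin{thm}\label{section}
If $d<8n/5$, every real vector bundle of rank $n$ over a CW complex of dimension at most $d$ is the normal bundle of a $C^\infty$ Haefliger structure.
\end{thm}
\begin{prf}
By Lemma \ref{stable} we must show that $o$ is zero in $(\tau_{<d}E_n)^1(BO(n))$. This group can be calculated on a finite skeleton of $BO(n)$, so its localisation at $\ell$ is $D^1(BO(n))$. It suffices to show that $o$ is zero there for every $\ell$.

\emph{Step 1.} The class $o$ vanishes on $B\Gamma_n$, and hence on $BN_\mu$. By Lemma \ref{transfer} its image in $\hat D^1(BO(n))$ is zero. So by (\ref{fracture}), $o$ is the image of a class $o^\flat\in(D^\flat)^1(BO(n))$. Since $o$ vanishes on $B\Gamma_n$, we have
$$o^\flat|_{B\Gamma_n}=\partial\delta\qquad\mbox{for some }\delta\in\hat D^0(B\Gamma_n),$$
where $\partial$ is now the connecting map of (\ref{fracture}). For any $\eta\in\hat D^0(BO(n))$ we may replace $o^\flat$ by $o^\flat-\partial\eta$, and $\delta$ by $\delta-\eta$. By Lemma \ref{transfer} we can arrange in this way that $\delta|_{BN_\mu}$ is torsion.

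\emph{Step 2.} We show that $o^\flat$ vanishes on $Y$, and also on $Z$ if $n$ is even. The group defining $Y'$ is a subgroup of $N_\mu$, because $O(1)^2\subset O_\mu$. So $\delta|_{Y'}$ is torsion. By Corollary \ref{test}(2) and Lemma \ref{isog}, the kernel of $\hat D^0(Y)\to\hat D^0(Y')$ is torsion. Hence $\delta|_Y$ is torsion.

Similarly $\delta$ is torsion on $B\mu^{n/2}$. Following the diagram of Lemma \ref{zigzag} from right to left, and using Lemma \ref{isog} at the two mod $\ell$ equivalences, we find that $\delta|_Z$ is torsion. The $D^\flat$-cohomology groups are rational vector spaces, so $\partial$ kills torsion. This proves the claim.

\emph{Step 3.} By Lemma \ref{split} we have $D^\flat=D^+\oplus D^-$, and correspondingly $o^\flat=o^++o^-$. Each component vanishes wherever $o^\flat$ does.

Let $J$ be the cofibre of $Y\to\bS$. By Corollary \ref{test}(1) it has no rational homology in degrees at most $d$. Hence $(D^+)^1(J)=0$ by (\ref{ahss}). So restriction from $BO(n)$ to $Y$ is injective on $(D^+)^1$, and $o^+=0$.

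If $n$ is odd then $(D^-)^1(BO(n))=0$. If $n$ is even then $o^-=0$ by Proposition \ref{detect}. Thus $o^\flat=0$, and so $o=0$.
\end{prf}

\begin{thm}\label{main}
Let $M$ be a smooth manifold without boundary, of dimension $n+k$, where $5k<3n$. Then every smooth field of $k$-planes on $M$ is homotopic through plane fields to the tangent field of a $C^\infty$ foliation.
\end{thm}
\begin{prf}
There is nothing to prove if $k=0$. Otherwise $n\geq2$ and $\dim M<8n/5$. Apply Theorem \ref{section} to the normal bundle of the plane field, and then Theorem \ref{hprin}.
\end{prf}

\begin{cor}
If $8k<3\dim M$, then $M$ has a $C^\infty$ foliation with leaves of dimension $k$ if and only if $TM$ has a subbundle of rank $k$.
\end{cor}

Our range falls short of the conjectured $k\leq n+1$. The constant $8/5$ arises because Proposition \ref{cells} realises $b_2$ in codimension $5$, whereas Bott's theorem would permit codimension $4$. More generally, we do not know whether $\mathrm{ph}_j$ is nonzero on $B\Gamma_{2j}$ for $j\geq2$.

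\begin{thebibliography}{99}

\bibitem{bg} J.~C.~Becker, D.~H.~Gottlieb, The transfer map and fiber bundles, Topology {\bf 14} (1975) 1-12.

\bibitem{bott} R.~Bott, On a topological obstruction to integrability, Proc. Sympos. Pure Math. {\bf 16} (1970) 127-131.

\bibitem{bh} R.~Bott, A.~Haefliger, On characteristic classes of $\Gamma$-foliations, Bull. Amer. Math. Soc. {\bf 78} (1972) 1039-1044.

\bibitem{bou} A.~K.~Bousfield, The localization of spectra with respect to homology, Topology {\bf 18} (1979) 257-281.

\bibitem{cm} A.~Connes, H.~Moscovici, Hopf algebras, cyclic cohomology and the transverse index theorem, Comm. Math. Phys. {\bf 198} (1998) 199-246.

\bibitem{gkr} S.~Galatius, A.~Kupers, O.~Randal-Williams, Cellular $E_k$-algebras, arXiv:1805.07184.

\bibitem{gol} W.~M.~Goldman, Flat bundles with solvable holonomy II: obstruction theory, Proc. Amer. Math. Soc. {\bf 83} (1981) 175-178.

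\bibitem{hm} T.~Hadfield, S.~Majid, Bicrossproduct approach to the Connes-Moscovici Hopf algebra, J. Algebra {\bf 312} (2007) 228-256.

\bibitem{hae} A.~Haefliger, Homotopy and integrability, in Manifolds, Amsterdam 1970, Lecture Notes in Math. {\bf 197}, Springer, 1971, 133-163.

\bibitem{hur} S.~Hurder, Classifying foliations, arXiv:0804.1240.

\bibitem{km} D.~Kotschick, S.~Morita, The Gel'fand-Kalinin-Fuks class and characteristic classes of transversely symplectic foliations, arXiv:0910.3414.

\bibitem{lur} J.~Lurie, Higher Algebra, 2017.

\bibitem{mat} J.~N.~Mather, Integrability in codimension 1, Comment. Math. Helv. {\bf 48} (1973) 195-233.

\bibitem{mil} J.~Milnor, On the homology of Lie groups made discrete, Comment. Math. Helv. {\bf 58} (1983) 72-85.

\bibitem{mr1} H.~Moscovici, B.~Rangipour, Hopf algebras of primitive Lie pseudogroups and Hopf cyclic cohomology, arXiv:0803.1320.

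\bibitem{mr2} H.~Moscovici, B.~Rangipour, Hopf cyclic cohomology and transverse characteristic classes, arXiv:1009.0955.

\bibitem{nar} S.~Nariman, On flat manifold bundles and the connectivity of Haefliger's classifying spaces, Proc. Amer. Math. Soc. {\bf 152} (2024).

\bibitem{th1} W.~Thurston, Foliations and groups of diffeomorphisms, Bull. Amer. Math. Soc. {\bf 80} (1974) 304-307.

\bibitem{th2} W.~Thurston, The theory of foliations of codimension greater than one, Comment. Math. Helv. {\bf 49} (1974) 214-231.

\bibitem{ts1} T.~Tsuboi, On the foliated products of class $C^1$, Ann. of Math. {\bf 130} (1989) 227-271.

\bibitem{ts2} T.~Tsuboi, On the connectivity of the classifying spaces for foliations, Adv. Math. {\bf 104} (1994) 171-224.

\end{thebibliography}
\end{document}
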